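\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ap}{\mathcal A_{\rm pol}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sm}{\mathsf m}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sD}{\mathsf D}
\newcommand{\sW}{\mathsf W}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
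\newcommand{\eps}{\varepsilon}
\newcommand{\Gm}{\overline{\Gamma_-}}
\allowdisplaybreaks

\begin{document}
\title{Optimal boundary regularity for the Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the boundary regularity of large solutions to the Landau equation in smooth bounded domains, conditional on hydrodynamic bounds. We treat diffuse, Maxwell and in-flow conditions and all $\gamma\in[-3,1]$, with an additional $L^p$ bound in velocity if $\gamma\le-2$. For diffuse reflection and in-flow, solutions are $C^{1/2}$ at the grazing set in the kinetic distance, the hydrodynamic fields have a square root singularity at the wall, and solutions are $C^{3/2}$ away from the grazing set. For the Coulomb potential, all three exponents are attained by solutions issued from smooth, compactly supported perturbations of a Maxwellian. In particular, the smoothness away from the grazing set known for linear equations fails for the Landau equation. We also prove that solutions are $C^\infty$ in all tangential variables and have asymptotic expansions of every order at every boundary point.
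\end{abstract}

\maketitle

\section{Introduction}

This article describes the behavior at a wall of solutions to the Landau equation
\begin{equation}\label{eq:Landau}
(\partial_t+v\cdot\nabla_x)f=Q(f,f)\quad\text{in }(0,T]\times\Omega\times\R^3,\qquad Q(h,f)=(a*h):D_v^2f+(c*h)f.
\end{equation}
Here $\Omega\subset\R^3$ is a smooth bounded domain, not necessarily convex, convolutions are in $v$, and
\[
a(v)=|v|^\gamma(|v|^2I-v\otimes v),\qquad \gamma\in[-3,1].
\]
Moreover, $c=2(\gamma+3)|v|^\gamma$ if $\gamma>-3$, and $c=8\pi\delta_0$ in the Coulomb case $\gamma=-3$.

In the absence of walls, solutions are smooth as long as their mass, energy and entropy densities are under control \cite{CSS18,GIMV19,HS20,Sne20}, with an additional assumption for very soft potentials. The corresponding theorem for the non-cutoff Boltzmann equation is due to Imbert and Silvestre \cite{IS22}. Ouyang and Silvestre \cite{OS23} asked how much of this conditional regularity survives in a bounded domain. Upper bounds for the Boltzmann equation were obtained in \cite{OS23,IL25}.

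This question is a main motivation for the boundary theory of linear kinetic Fokker-Planck equations. After the H\"older estimates in \cite{HJV14,Sil22,Zhu24} and the treatment of specular reflection in \cite{RW25}, Kim and Weidner \cite{KW26a} settled the case of diffuse reflection and in-flow. When the coefficients are smooth, solutions are $C^{1/2}$ at the grazing set and $C^\infty$ everywhere else. They also proved expansions at the grazing set of any order below $7/2$, and later obtained boundary Harnack estimates \cite{KW26b} and the optimal exponent for Maxwell conditions \cite{KW26c}.

For the Landau equation itself, the results we are aware of concern solutions close to a Maxwellian \cite{GHJO20,CM24,KS26,OW26}. The closest to ours are the last two. Ouyang and Wu \cite{OW26} construct such solutions for diffuse reflection and in-flow, show that they are $C^{1/2}$, and bound two velocity derivatives near the grazing set. Kim and Seo \cite{KS26} treat non-isothermal walls and obtain energy estimates for finitely many tangential derivatives.

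We answer the question of conditional regularity for the Landau equation with diffuse, Maxwell and in-flow conditions, without any smallness assumption. The answer differs from the linear one. The coefficients in \eqref{eq:Landau} are integrals over all velocities, so they inherit a singularity from the grazing set and pass it on to the rest of the boundary.

\subsection{Optimal regularity estimates}

Let $n_x$ be the outer unit normal. We denote by $\Gamma_+$, $\Gamma_-$, $\Gamma_0$ the subsets of $(0,T]\times\partial\Omega\times\R^3$ where $v\cdot n_x$ is positive, negative, and zero, and set $\Gm=\Gamma_-\cup\Gamma_0$. We impose
\begin{equation}\label{eq:BC}
f=\alpha\cR f+\cM\,j[f]+g\quad\text{on }\Gamma_-,\qquad \alpha\in[0,1),
\end{equation}
where
\[
\cR f(t,x,v)=f(t,x,v-2(v\cdot n_x)n_x),\qquad j[f](t,x)=\int_{\R^3}f\,(v\cdot n_x)_+\dd v.
\]
The functions $\cM,g\ge0$ are smooth on $[0,T]\times\partial\Omega\times\R^3$, and they and their derivatives decay faster than every power of $\jb v=(1+|v|^2)^{1/2}$. This includes in-flow ($\alpha=0$, $\cM=0$), diffuse reflection with variable wall temperature ($\alpha=0$, $g=0$), and Maxwell's condition with any constant accommodation coefficient $1-\alpha>0$.

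By a \emph{solution} we mean a function $f\ge0$ that is continuous on $[0,T]\times\overline\Omega\times\R^3$, is smooth in $(0,T]\times\Omega\times\R^3$, satisfies \eqref{eq:Landau} and \eqref{eq:BC}, and is such that $\jb v^qf$ is bounded for every $q$. These assumptions are only qualitative. Our quantitative assumption is that, for all $(t,x)$,
\begin{equation}\label{eq:H}
\int f\dd v\ge M_0^{-1},\qquad \int f\log f\dd v\le M_0,\qquad \|\jb v^{k_\gamma}f\|_{L^1_v\cap L^p_v}\le M_0.
\end{equation}
Here $k_\gamma=\max\{2,2+\gamma,-\gamma\}$. We take $p=1$ if $\gamma>-2$, and fix any finite $p>3/(5+\gamma)$ if $\gamma\le-2$. For $\gamma\in(-2,0]$, these are exactly the usual bounds on mass, energy and entropy.

For $z=(t,x,v)$ with $x$ near $\partial\Omega$, let $\bar x$ be the closest boundary point and write
\[
d=|x-\bar x|,\qquad w=-v\cdot n_{\bar x},\qquad r=(d^2+w^6)^{1/6},\qquad \bar z=(t,\bar x,v+wn_{\bar x})\in\Gamma_0.
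\]
The relevant exponents are
\[
\sigma=\frac1\pi\arccos\frac\alpha2\in\Big(\frac13,\frac12\Big],\qquad \lambda=3\sigma-1\in\Big(0,\frac12\Big].
\]
\emph{For diffuse reflection and in-flow, $\lambda=\sigma=1/2$.} The space $C^\lambda_{\rm kin}$ is defined by the kinetic distance $\max\{|t-\tilde t|^{1/2},|x-\tilde x-(t-\tilde t)\tilde v|^{1/3},|v-\tilde v|\}$. All other H\"older spaces are Euclidean. The explicit profile $\phi_\lambda$ is given in Lemma \ref{lem:phi}. A \emph{velocity average} is a function $m_\varphi(t,x)=\int\varphi f\dd v$, where $\varphi(x,v)$ is smooth and each of its derivatives grows at most polynomially in $v$.

\begin{theorem}\label{thm:main}
Let $f$ be a solution satisfying \eqref{eq:H}, and let $t_0\in(0,T)$, $q\ge0$. Then the following hold for $t\in[t_0,T]$.
\begin{itemize}
\item[(i)] We have $\|\jb v^qf\|_{C^\lambda_{\rm kin}([t_0,T]\times\overline\Omega\times\R^3)}\le C$. There are $f_0,f_1,\kappa\in C^\infty(\Gamma_0)$, rapidly decaying with all derivatives, such that for $d$ small and $|w|\le1$,
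\[
\big|f(z)-f_0(\bar z)-f_1(\bar z)w-\kappa(\bar z)\,\phi_\lambda(a_0(\bar z)d,w)\big|\le C\jb v^{-q}r^{1+\lambda},
\]
where $a_0=(a*f)n_x\cdot n_x$ on $\Gamma_0$.
\item[(ii)] Every velocity average belongs to $C^\sigma([t_0,T]\times\overline\Omega)$, and
\[
m_\varphi(t,x)=m_\varphi(t,\bar x)+d^{\sigma}\int\varphi(\bar x,v)\dd\nu_{t,\bar x}(v)+O(d^{\sigma+1/4}).
\]
Here $\nu_{t,\bar x}$ is the measure on the plane $\{v\cdot n_{\bar x}=0\}$ with density $c_\lambda a_0^\sigma\kappa$, and $c_\lambda>0$ depends only on $\lambda$.
\item[(iii)] The solution is locally $C^{1,\sigma}$ in $([t_0,T]\times\overline\Omega\times\R^3)\setminus\Gamma_0$. Locally uniformly in $\{w\ne0\}$,
\[
f(t,x,v)=f(t,\bar x,v)-d\,\partial_nf(t,\bar x,v)+\frac{Q(\nu_{t,\bar x},f(t,\bar x,\cdot))(v)}{(1+\sigma)\,w}\,d^{1+\sigma}+O(d^{\sigma+5/4}).
\]
\end{itemize}
All bounds depend on $f$ only through $M_0$ and finitely many of the norms $\|\jb v^lf(0)\|_{L^\infty}$.
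\end{theorem}

In particular, the estimates use no regularity of the initial datum, and they hold up to the final time.

\subsection{Sharpness}

The three singular terms in Theorem \ref{thm:main} are governed by the single function $\kappa$. Our second result shows that they do occur. Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

\begin{theorem}\label{thm:sharp}
In the setting of Theorem \ref{thm:main}, the following hold.
\begin{itemize}
\item[(a)] If $\kappa\not\equiv0$, then the exponent $\lambda$ in (i) cannot be increased, nor can the exponent $\sigma$ in (ii) for a suitable $\varphi$. If in addition $\gamma\notin\{-2,0\}$ or $\kappa\ge0$, then there is a point of $\Gamma_+$ near which $f\notin C^{1,\sigma+\eps}$ for every $\eps>0$.
\item[(b)] If $\cM=g=0$, then $\kappa>0$ on $\Gamma_0\cap\{t<T\}$. In particular, the mass density is no better than $C^\sigma$ at any point of the wall.
\item[(c)] Let $\cM=(1-\alpha)\sqrt{2\pi}\mu$ and $g=0$. Given $T$, $M_0$ and $\eps\in(0,1)$, there is $h_0\in C_c^\infty(\Omega\times B_2)$, odd in $v$ and with $|h_0|\le1$, such that $\kappa\not\equiv0$ for every solution satisfying \eqref{eq:H} with $f(0)=(1+\eps h_0)\mu$.
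\end{itemize}
\end{theorem}

Parts (b) and (c) do not assert that solutions exist. For diffuse reflection, existence is provided by \cite{OW26}, which gives an unconditional statement.

\begin{corollary}\label{cor:sharp}
Let $\gamma\in[-3,1]\setminus\{-2,0\}$ and consider diffuse reflection with $\cM=\sqrt{2\pi}\mu$. In every smooth bounded domain there are global solutions, with $f(0)-\mu\in C_c^\infty(\Omega\times B_2)$ arbitrarily small in $L^\infty$, for which the exponents $\frac12$, $\frac12$ and $\frac32$ in Theorem \ref{thm:main} are all optimal.
\end{corollary}

A square root profile of the density was found by Titulaer \cite{Tit84}, through asymptotic analysis, for the stationary Klein-Kramers equation at an absorbing wall. For the linearized cutoff Boltzmann equation, the gradient of the moments diverges only logarithmically \cite{CH14}. Takata and Hattori \cite{TH21} observed numerically, in a Lorentz gas, that long range interactions make this divergence stronger. Our results confirm that effect for the Landau equation and identify the rate.

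\subsection{Expansions of arbitrary order}

Our third result characterizes the higher order asymptotics at the boundary completely. We use the flattened coordinates $(y,d,w)$ of Subsection \ref{sub:flat}, in which $y=(t,x',v')$ parametrizes $\Gamma_0$. Let $E\subset[0,\infty)$ be the discrete set of all finite sums, including $0$, of the numbers $1$, $\lambda$, $4-\lambda$, $\gamma+3$.

\begin{theorem}\label{thm:all}
Let $f$ be a solution satisfying \eqref{eq:H}. Then all derivatives of $f$ in $y$ are H\"older continuous up to the wall, including at $\Gamma_0$. For every $N\in(0,\infty)\setminus E$ we have, locally uniformly,
\begin{align*}
f&=\sum r^\zeta(\log r)^k\,f_{\zeta,k}(y,w/d^{1/3})+O(r^N)&&\text{near }\Gamma_0,\\
f&=\sum d^{\zeta/3}(\log d)^k\,\tilde f_{\zeta,k}(y,w)+O(d^{N/3})&&\text{near }\Gamma_\pm,\\
m_\varphi&=\sum d^{\zeta/3}(\log d)^k\,m_{\zeta,k}(t,x')+O(d^{N/3})&&\text{near }\partial\Omega.
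\end{align*}
The sums run over $\zeta\in E\cap[0,N)$ and finitely many integers $k\ge0$. All coefficients are smooth, and the $f_{\zeta,k}$ are bounded in their last variable. The remainders keep their order under repeated application of $\partial_y$, $d\partial_d$ and $r\partial_w$.
\end{theorem}

\subsection{Strategy of the proof}

\subsubsection{Tangential regularity}
A Schauder bootstrap up to the wall cannot be iterated, since the coefficients are no better than $C^\sigma$. We differentiate instead along vector fields tangent to the wall and to the grazing set. This creates source terms involving $D_v^2f$, which are barely subcritical along the whole boundary. We control them by an explicit barrier that works for measurable coefficients. Difference quotients in $(t,x')$ were used in \cite{KW26a} to study $j[f]$. Here we also need the dilations $d\partial_d$ and $w\partial_w$, which preserve the form of both the boundary condition and the convolutions.

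\subsubsection{Expansions}
Once $f$ is smooth in $y$, this variable becomes a parameter, and the equation is a perturbation of $w\partial_du=\partial_w^2u$. Dilations act compactly on the solutions of this model, so its expansions of all orders follow from spectral theory and an ODE. To handle the nonlinearity, we encode expansions by polynomials in two dilation fields that almost annihilate $f$, as in Melrose's calculus on manifolds with corners \cite{Mel92}. The convolutions couple the expansions at $\Gamma_0$ and at $\Gamma_\pm$, so the two have to be improved together.

\subsubsection{Sharpness}
For Maxwell's condition, $f/\mu$ does not depend on $v$ on $\Gamma_0$. If $\kappa\equiv0$, a barrier with a cusp cannot touch $f/\mu$ on $\Gamma_0$. Such barriers allow us to push $f/\mu$ up at one grazing velocity and down at another, which is a contradiction.

\subsection{Outline}
Section \ref{sec:prelim} collects preliminary results, and Section \ref{sec:upper} contains the pointwise bounds. We prove a linear H\"older estimate in Section \ref{sec:holder} and tangential regularity in Section \ref{sec:tang}. Section \ref{sec:1D} treats the model problem. Theorems \ref{thm:main}, \ref{thm:all} and \ref{thm:sharp} are proved in Sections \ref{sec:opt}, \ref{sec:all} and \ref{sec:sharp}, respectively.

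\section{Preliminaries}\label{sec:prelim}

We write $\cT=\partial_t+v\cdot\nabla_x$ and consider operators
\[
L=\cT-A:D_v^2-B\cdot\nabla_v
\]
with $A$ symmetric and positive definite, and $A$, $\nabla_vA$, $B$ locally bounded. They can also be written in divergence form, which gives a meaning to weak subsolutions.

\subsection{Interior regularity}
Let $Q_\rho=(-\rho^2,0]\times B_{\rho^3}\times B_\rho$. We use three known results.

\begin{lemma}\label{lem:int}
Assume $\Lambda^{-1}I\le A\le\Lambda I$ and $|\operatorname{div}_vA|+|B|\le1$ in $Q_1$.
\begin{itemize}
\item[(a)] If $u\ge0$ and $Lu\le F$ weakly, then $\sup_{Q_{1/2}}u\le C(\Lambda)(\|u\|_{L^2(Q_1)}+\|F\|_{L^\infty(Q_1)})$.
\item[(b)] There are $\vartheta\in(0,1)$ and a cylinder $Q^-\subset Q_1$, depending only on $\Lambda$, with the following property. If $0\le u\le1$, $Lu\le0$ weakly, and $u=0$ on at least half of $Q^-$, then $u\le1-\vartheta$ in $Q_\vartheta$.
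\item[(c)] If $u$ is smooth, $\beta\in(0,1)$, and $[A]_{C^\beta(Q_1)}+[B]_{C^\beta(Q_1)}\le1$, then
\[
\|(\nabla_vu,D_v^2u)\|_{C^{\beta/3}(Q_{1/2})}\le C(\Lambda,\beta)\big(\operatorname{osc}_{Q_1}u+\|Lu\|_{C^\beta(Q_1)}\big).
\]
\end{itemize}
\end{lemma}

Part (a) is proved in \cite{GIMV19}. Part (b) is the weak Harnack inequality of \cite{GM22} applied to $1-u$. Part (c) is the Schauder estimate of \cite{IM21}, weakened so as to involve Euclidean norms only.

For a positive definite matrix $\sP$, let $Q^\sP_\rho(z_0)$ be the image of $Q_1$ under
\begin{equation}\label{eq:scale}
(t,x,v)\mapsto(t_0+\rho^2t,\ x_0+\rho^2tv_0+\rho^3\sP x,\ v_0+\rho\sP v).
\end{equation}
This map turns $\rho^2L$ into an operator of the same form, with coefficients $\sP^{-1}A\sP^{-1}$ and $\rho\sP^{-1}B$. As in \cite{CSS18}, we use it to remove the anisotropy at large velocities.

\subsection{The outgoing boundary}
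We call a function \emph{regular} if it is continuous up to the boundary and smooth in the interior. The extension by zero in the next lemma is taken from \cite{Sil22}.

\begin{lemma}\label{lem:out}
Let $u$ be regular.
\begin{itemize}
\item[(a)] Let $z_0$ be an interior point or a point of $\Gamma_+$, with $t_0\in(0,T]$. If $Lu\le-c<0$ near $z_0$, then $u$ has no local maximum at $z_0$.
\item[(b)] Let $Q=Q_\rho^\sP(z_0)$ with $t_0\le T$. Assume that $Lu\le F$, with $F\ge0$, in the part of $Q$ inside the domain, and that $u<0$ on $\overline Q\cap(\Gm\cup\{t=0\})$. If the rescaled coefficients satisfy the assumptions of Lemma \ref{lem:int}, then parts (a) and (b) of that lemma apply to $u_+$, extended by zero and rescaled.
\end{itemize}
\end{lemma}

\begin{proof}
(a) After subtracting $|z-z_0|^4$, the maximum would be strict. If $z_0\in\Gamma_+$, we also subtract $\eps/d$, and note that $L(-\eps/d)=\eps d^{-2}v\cdot\nabla d<0$ near $z_0$. For small $\eps$ the resulting function has a local maximum at an interior point near $z_0$. Applying $L$ there gives a nonnegative number, a contradiction.

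(b) Let $\chi$ be smooth and nondecreasing, with $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. By compactness, $v\cdot\nabla d<0$ on $\overline Q\cap\{u\ge0,\ d\le\eps\}$ for small $\eps$. Hence $\chi(d/\eps)u_+$ is a Lipschitz weak subsolution in all of $Q$, where we set $A=\sP^2$ and $B=0$ outside the domain. Now let $\eps\to0$.
\end{proof}

\subsection{Ellipticity}
From now on, $f$ is a solution satisfying \eqref{eq:H}. Fix $\eps_0\in(0,1)$ with $3/p<5+\gamma-\eps_0$. For $\eps\in[0,\eps_0]$,
\begin{equation}\label{eq:near}
\int_{|\xi|<\jb v/2}|\xi|^{\gamma+2-\eps}f(v-\xi)\dd\xi\le C\jb v^{(\gamma+2)_+-k_\gamma}\le C\jb v^\gamma.
\end{equation}
Indeed, $\jb{v-\xi}\ge\jb v/2$, and we use the $L^p$ bound for $|\xi|<1$ and the $L^1$ bound for $|\xi|\ge1$. The following estimate is classical, see for instance \cite{CSS18}.

\begin{lemma}\label{lem:ell}
Define the symmetric matrix $a_*(v)$ by $a_*(v)e\cdot e=\jb v^\gamma(|e|^2+|v\times e|^2)$. Then $C^{-1}a_*\le a*f\le Ca_*$.
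\end{lemma}

\begin{proof}
For $|e|=1$ we have $(a*f)e\cdot e=\int|v-v_*|^\gamma|(v-v_*)\times e|^2f(v_*)\dd v_*$. Where $|v-v_*|\ge\jb v/2$, the integrand is at most $C(a_*(v)e\cdot e)\jb{v_*}^{2+\gamma_+}f(v_*)$. Together with \eqref{eq:near}, this gives the upper bound.

By \eqref{eq:H} there are $R_0,\eta_0>0$ such that $f$ has mass at least $1/(2M_0)$ on the set of $v_*\in B_{R_0}$ at distance at least $\eta_0$ from the line $v+\R e$. On this set, $|v-v_*|$ is comparable to $\jb v$ and $|(v-v_*)\times e|\ge\max\{\eta_0,|v\times e|-R_0\}$. The lower bound follows.
\end{proof}

\section{Pointwise bounds and flattening of the boundary}\label{sec:upper}

\subsection{Pointwise bounds}
As in \cite{OS23}, we use that the hydrodynamic bounds control the flux: $j[f]\le M_0$.

\begin{proposition}\label{prop:decay}
For every $q$ we have $f\le C_q\jb v^{-q}$, where $C_q$ depends on $f$ only through $M_0$ and one of the norms $\|\jb v^lf(0)\|_{L^\infty}$.
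\end{proposition}

\begin{proof}
Let $A=a*f$, $B=0$ and $\bar c=c*f$, so that $Lf=\bar cf$.

\textbf{Step 1. Boundedness.} Let $m=\max f=f(z_0)$. On $\Gm\cup\{t=0\}$ we have $f\le\alpha m+C$. If $m$ is large, $u=f-(1+\alpha)m/2$ is therefore negative there. Define $\ell$ by
\[
m\ell^{3/p}=\jb{v_0}^{-k_\gamma},\qquad\text{so that}\qquad \ell\le m^{-1/3}\jb{v_0}^{-2/3},\qquad m\ell^{5+\gamma}\le\jb{v_0}^\gamma\ell^{\eps_0}.
\]
For $|v-v_0|\le1$ we split the convolutions defining $\operatorname{div}_vA$ and $\bar c$ into three parts. We use $f\le m$ for $|\xi|<\ell$, then \eqref{eq:near} for $\ell\le|\xi|<\jb v/2$, and the moment bound for larger $\xi$. This gives
\[
|\operatorname{div}_vA|\le C\jb{v_0}^\gamma(\ell^{\eps_0-1}+\jb{v_0}),\qquad \bar c\le C\jb{v_0}^\gamma\ell^{\eps_0-2}.
\]
For $\gamma=-3$, the second bound follows directly from $\bar c\le8\pi m$.

Let $\sP=a_*(v_0)^{1/2}$ and $\rho=\Theta\ell\jb{v_0}^{-\gamma/2-2/3}$, with $\Theta$ to be chosen. The eigenvalues of $\sP$ are $\jb{v_0}^{\gamma/2}$ and, twice, $\jb{v_0}^{\gamma/2+1}$. Hence $\det(\rho\sP)=\Theta^3\ell^3$, and
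\[
\rho|\sP|+\rho|\sP^{-1}\operatorname{div}_vA|+\rho\,\bar c^{1/2}\le C\Theta(\ell^{\eps_0}+\ell\jb{v_0}^{1/3})\le C\Theta m^{-\eps_0/3}.
\]
If $m$ is large in terms of $\Theta$, Lemmas \ref{lem:ell}, \ref{lem:out}(b) and \ref{lem:int}(a) yield
\[
\frac{1-\alpha}2\,m\le Cm\bigg(\frac{|\{u>0\}\cap Q^\sP_\rho(z_0)|}{|Q^\sP_\rho(z_0)|}\bigg)^{1/2}+\frac{1-\alpha}4\,m,
\]
with $C$ independent of $\Theta$. Thus, for some $(t,x)$, we have $f>m/2$ on a subset of $B_1(v_0)$ of measure at least $\Theta^3\ell^3/C$. By \eqref{eq:H}, $\Theta^3\ell^3m^p\le C\jb{v_0}^{-pk_\gamma}=C\ell^3m^p$. This is false if $\Theta$ is fixed large enough, so $m\le C$.

\textbf{Step 2. Decay.} Now $\bar c\le C\jb v^{\gamma_+}$. For $\omega=\jb v^{-q}$ with $q$ large, Lemma \ref{lem:ell} gives
\[
A:D^2\omega+\bar c\,\omega\le\big(-q\jb v^\gamma/C+Cq^2\jb v^{\gamma-2}+C\jb v^{\gamma_+}\big)\omega\le(C_1-1)\omega
\]
for some $C_1=C_1(q)$. Let $m_q=\max e^{-C_1t}f/\omega$. By Lemma \ref{lem:out}(a), applied to $f-m_qe^{C_1t}\omega$, this maximum is attained at $t=0$ or on $\Gm$. In the latter case, \eqref{eq:BC} gives $m_q\le\alpha m_q+C_q$.
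\end{proof}

\subsection{Flattening}\label{sub:flat}
Let $X_0(x')$ be a local parametrization of $\partial\Omega$ and $X(x',d)=X_0(x')-d\,n_{X_0(x')}$, where $0\le d<1$ is small. We compose $f$ with $(t,x,v)\mapsto(t,X(x),DX(x)v)$ and keep its name. Then $x=(x',d)$ and $v=(v',w)$, with $d,w$ as in the introduction, and we set $y=(t,x',v')$. The problem becomes
\begin{equation}\label{eq:flat}
Lf=\bar cf\quad\text{in }\{d>0\},\qquad f-\alpha\cR f=G:=\cM j[f]+g\quad\text{on }\Gm=\{d=0,\ w\ge0\}.
\end{equation}
Here $\cR$ changes the sign of $w$, and $j[f]=\int f|_{d=0}\,w_-\dd v$, a Jacobian being absorbed into $\cM$. The coefficients are
\[
B=DX^{-1}D^2X(v,v),\qquad A=K_a*f,\qquad \bar c=K_c*f,
\]
with $K_a=|\det DX|\,DX^{-1}a(DXv)DX^{-T}$ and $K_c=|\det DX|\,c(DXv)$. A \emph{kernel} is a function $K(x,v)$ that is smooth for $v\ne0$ and homogeneous in $v$ of degree greater than $-3$, or a constant multiple of $\delta_0(v)$. Thus $K_a$ and $K_c$ are kernels.

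Estimates in these coordinates are understood to be local in $(t,x)$, for $t\in(0,T]$ and $d\ge0$, and global in $v$. We write
\begin{align*}
u\lesssim\omega\quad&\text{if }|u|\le C_q\jb v^{-q}\omega\text{ for every }q,\\
u=O(\omega)\quad&\text{if }|u|\le C\jb v^N\omega\text{ for some }N.
\end{align*}
By Lemma \ref{lem:ell} and Proposition \ref{prop:decay}, there is $\Lambda$ such that for every $R_0\ge1$, the following hold on $\{|v|\le R_0\}$ with $\sm=CR_0^N$:
\begin{equation}\label{eq:struct}
\sm^{-1}I\le A\le\sm I,\qquad |v|+|B|+|\nabla_vA|\le\sm,\qquad A(z)\le\Lambda A(\tilde z)\ \text{ if }|z-\tilde z|\le\sm^{-1}.
\end{equation}
A small interior ball of $\Omega$ can be translated into $\{0<d<1\}$. We regard it as a chart that does not meet the wall, so that Section \ref{sec:tang} also provides interior estimates of every order.

\section{H\"older estimates with singular source terms}\label{sec:holder}

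Set $s=w/d^{1/3}$ and $\delta=(d/r)^{1/2}$. The number $\delta\le d^{1/3}$ is comparable to the radius of the largest two-sided kinetic cylinder around a point that avoids the wall. A function of $(d,w)$ is \emph{homogeneous of degree} $\zeta$ if $u(\rho^3d,\rho w)=\rho^\zeta u(d,w)$.

\begin{proposition}\label{prop:holder}
Let $\sm\ge2$ and $\eta\in(0,\frac13]$. Let $\mathcal O\subset\{t>0,\ |d|<1\}$ be open and symmetric in $w$, let $D=\mathcal O\cap\{d\ge0,\ t\le T\}$, and let $D'=D\cap\{\operatorname{dist}(\cdot,\partial\mathcal O)\ge1/\sm\}$. Assume that \eqref{eq:struct} holds in $D$, and that $u$ is regular with
\[
|u|\le1,\qquad |Lu|\le d^\eta\delta^{-2}\quad\text{in }D.
\]
There are $\beta\in(0,\frac13)$ and $N$, depending only on $\Lambda,\eta,\alpha$, such that:
\begin{itemize}
\item[(a)] For $z=(y,d,w)\notin\Gm$ and $\tilde z$ in $D'$, we have $|u(z)-u(\tilde z)|\le\sm^N(d+w_-)^{-3\beta}|z-\tilde z|^\beta$.
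\item[(b)] If $[u-\alpha\cR u]_{C^\eta(\Gm\cap D)}\le1$, then $[u]_{C^\beta(D')}\le\sm^N$.
\end{itemize}
\end{proposition}

The proof relies on the following barrier.

\begin{lemma}\label{lem:barrier}
There are $\beta\in(0,\eta)$, $c>0$, and a regular function $\Psi(d,w)\ge0$, homogeneous of degree $\beta$, such that $\Psi=\alpha\cR\Psi$ on $\Gm$ and, for all $a\in[\Lambda^{-1},\Lambda]$,
\[
w\partial_d\Psi-a\partial_w^2\Psi\ge c\,r^{\beta-3\eta}d^\eta\delta^{-2}\ge c\,r^{\beta-2},\qquad |\partial_w\Psi|\le Cr^{\beta-1},\qquad |\partial_d\Psi|\le Cd^{\beta/3-1}.
\]
\end{lemma}

\begin{proof}
Let $\ell=\sqrt{6\Lambda}$, $\omega(s)=\jb{s-\ell}^{-1-3\eta}$ and $Y(s)=\int_s^\infty\omega$. We have $\omega'>0$ for $s<\ell$, and $\omega'\ge-\omega$ everywhere. Since $r$ is comparable to $d^{1/3}\jb s$,
\[
(w\partial_d-a\partial_w^2)Y(s)=d^{-2/3}\Big(\frac{s^2}3\omega+a\omega'\Big)\ge c\,d^{-2/3}\jb s^{1-3\eta}\ge c\,r^{-2}(d/r^3)^{\eta-1}.
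\]
Set $\Psi=r^\beta(Y_0+Y(s))$ with $Y_0=\frac\alpha{1-\alpha}Y(-\infty)$. This choice gives the boundary condition. The terms of $(w\partial_d-a\partial_w^2)\Psi$ in which a derivative falls on $r^\beta$ are bounded by $C\beta r^{\beta-2}$, and are absorbed if $\beta$ is small. The bounds on the derivatives follow from $\jb s\,\omega\le C(d/r^3)^\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:holder}]
We write $\sM$ for powers of $\sm$, which may change from line to line. Each step holds on a slightly smaller set than the previous one, always containing $D'$.

Given $z_0$, let $\Psi_0=\sM\,\Psi(A_{33}(z_0)d,w)$. The drift term in $L\Psi_0$ is bounded by $\sM r^{\beta-1}$. It is absorbed by the main term where $r\le1/\sM$, and is bounded by $\sM$ elsewhere. Hence
\begin{equation}\label{eq:Psi0}
L\Psi_0\ge2d^\eta\delta^{-2}-\sM,\qquad[\Psi_0]_{C^{\beta/3}}\le\sM\qquad\text{in }D\cap B_{1/\sm}(z_0).
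\end{equation}
As $d^\eta\delta^{-2}\ge d^{-1/3}$, we have $L\Psi_0\ge d^\eta\delta^{-2}\ge1$ where $d\le1/\sM$.

\textbf{Step 1. Proof of (a).} Let $z_0\notin\Gm$, $e=d_0+(w_0)_-$ and $\sP=A(z_0)^{1/2}$. For $\rho\le e/\sM$, the closure of $Q=Q^\sP_\rho(z_0)$ avoids $\Gm$, and the rescaled coefficients satisfy the assumptions of Lemma \ref{lem:int}. Let $\Xi$ be $\Psi_0+\sM t$ minus its infimum over $Q\cap D$. Then $L\Xi\ge|Lu|$ and $0\le\Xi\le\sM\rho^{\beta/3}$.

Let $\bar u$ be the midpoint of the range of $u$ in $Q\cap D$. The two functions $\pm(u-\bar u)-\Xi$ are subsolutions, and they are never both positive. One of their positive parts, extended by zero, therefore vanishes on half of the image of $Q^-$. By Lemmas \ref{lem:out}(b) and \ref{lem:int}(b),
\[
\operatorname{osc}_{Q^\sP_{\vartheta\rho}(z_0)\cap D}u\le(1-\vartheta/2)\operatorname{osc}_{Q^\sP_\rho(z_0)\cap D}u+\sM\rho^{\beta/3}.
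\]
By iteration, the oscillation at scale $\rho$ is at most $\sM(\rho/e)^{\beta'}$ for some $\beta'>0$. The cylinder contains all $z$ with $t\le t_0$ and $|z-z_0|\le\rho^3/\sM$. Taking as $z_0$ the later of two nearby points, we obtain (a).

\textbf{Step 2. Modulus at the boundary.} Let $z_0\in\Gamma_0$. If $\alpha=0$, we allow any $z_0\in\Gm$. In both cases $\Psi_0(z_0)=0$. For $\rho\le1/\sM$, consider in $D\cap\overline{B_\rho(z_0)}$ the function
\[
W=u(z_0)+\frac{\rho^\eta}{1-\alpha}+2\rho^{-2}|z-z_0|^2+\sM\rho^{-2}\Psi_0.
\]
We have $L(u-W)\le-1$, and $u\le W$ on the sphere. The assumption in (b) gives $u-W\le\alpha\cR(u-W)$ on $\Gm$. By Lemma \ref{lem:out}(a) and $\alpha<1$, the maximum of $u-W$ cannot be positive. The same applies to $-u$. Hence $|u(z)-u(z_0)|\le\sM\rho^\eta$ for $|z-z_0|\le\rho^{9/\beta}$, which is a H\"older modulus at $z_0$.

\textbf{Step 3. Proof of (b).} Let $z,\tilde z\in\Gamma_+\cup\Gamma_0$. If $|z-\tilde z|\le|w|^6$, we use (a). Otherwise, we compare both points with the projection of $z$ to $\Gamma_0$ and use Step 2. Thus $u$ is H\"older continuous on $\Gamma_+\cup\Gamma_0$ with seminorm $\sM$. By the boundary condition, the same holds on $\Gm$.

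We may now apply Step 2 with $\alpha=0$ and a smaller $\eta$ at every point of $\Gm$. Combining this with (a) in the same way, with $d+w_-$ in place of $|w|$, proves (b).
\end{proof}

We return to the operator in \eqref{eq:flat}. Let $\cH$ be the space of functions $u$ for which there is $\beta>0$ such that $\jb v^qu\in C^\beta$ up to the wall, for all $q$. Let $\cH_0$ consist of those vanishing on $\{d=0\}$, and let
\[
\cX=\{u\in\cH\text{ regular}:\ \delta\nabla_vu\in\cH_0,\ \delta^2D_v^2u\in\cH_0\}.
\]
If $u\lesssim1$ and its $C^\beta$ seminorm on $\{|v|\le R_0\}$ grows polynomially in $R_0$, then $u\in\cH$ with exponent $\beta/2$. If $u\in\cH$ and $K$ is a kernel, then $K*u$ is H\"older continuous with polynomial growth. Such functions, as well as $\delta$, are multipliers of $\cH$ and $\cH_0$.

\begin{corollary}\label{cor:linear}
We have $f\in\cX$. Moreover, the following hold for regular $u\lesssim1$.
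\begin{itemize}
\item[(a)] Assume $Lu\lesssim d^\eta\delta^{-2}$, and that $u-\alpha\cR u$ or $u-\alpha\cR u-\cM j[u]$ belongs to $C^\eta(\Gm)$. Then $u\in\cH$, with an exponent depending only on $\Lambda,\eta,\alpha$.
\item[(b)] If $u\in\cH$ and $\delta^2Lu\in\cH_0$, then $u\in\cX$.
\end{itemize}
The resulting bounds depend on $u$ only through the assumed ones.
\end{corollary}

\begin{proof}
(a) By Proposition \ref{prop:holder}(a) and interpolation with $u\lesssim1$, we have $u(z)-u(\tilde z)\lesssim(|z-\tilde z|/|w|^3)^{\beta/2}$ for points of $\Gamma_+$ with the same velocity. Integrating against $w_-$ shows that $j[u]$ is H\"older continuous. Now Proposition \ref{prop:holder}(b) applies. In particular $f\in\cH$, so $A$ and $\bar c$ are H\"older continuous.

(b) Fix $z_0$ with $d_0>0$, and let $\sP=A(z_0)^{1/2}$ and $\rho=\delta(z_0)/(C\jb{v_0}^N)$ with $C,N$ large. Recall that $\delta^2|w|\le d$, $\delta^3\le d$ and $\delta\le r$. Hence, in the variables \eqref{eq:scale}, the functions $d/d_0$ and $w/r(z_0)$ have small gradients in $Q_1$. So $\delta/\delta(z_0)$ is comparable to $1$ and uniformly Lipschitz there.

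The cylinder $Q_\rho^\sP(z_0)$ has diameter at most $d_0^{1/3}$. The right-hand side in Lemma \ref{lem:int}(c) is therefore $\lesssim d_0^{\beta/3}$ for some $\beta>0$. It follows that $\delta\nabla_vu$ and $\delta^2D_v^2u$ are $\lesssim d^{\beta/3}$. It also follows that they are $C^{\beta/3}$ on balls of radius $(d/\jb v)^N/C$, with seminorm at most $C(\jb v/d)^N$. As in Step 3 above, these two facts imply that they belong to $\cH_0$. This applies in particular to $u=f$.
\end{proof}

\section{Tangential regularity of arbitrary order}\label{sec:tang}

Consider the commuting vector fields
\[
\cV=\{\partial_t,\ \partial_{x_1},\ \partial_{x_2},\ \partial_{v_1},\ \partial_{v_2},\ d\partial_d,\ w\partial_w\},
\]
and let $Z=d^{1/3}\partial_w$. For $V\in\cV$, the commutator $[V,Z]$ is a constant multiple of $Z$. We write $V^J$ for products of elements of $\cV$. We define two spaces of smooth functions in $\{d>0\}$:
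\[
\cA=\{u:Z^kV^Ju\lesssim1\text{ for all }k,J\},\qquad \Ap=\{u:Z^kV^Ju=O(1)\text{ for all }k,J\}.
\]
Both are preserved by $r\partial_w=(d^{1/3}/r)^5Z+(w/r)^5w\partial_w$. For a kernel $K$ and $V\in\cV\cup\{Z\}$,
\begin{equation}\label{eq:conv}
V(K*u)=K*Vu+K^V*u,
\end{equation}
where $K^V$ is again a kernel. Namely, $K^V=VK$ for $V=\partial_{x_i}$ and $V=d\partial_d$, $K^V=\partial_w(wK)$ for $V=w\partial_w$, and $K^V=0$ otherwise.

\begin{proposition}\label{prop:conormal}
We have $V^Jf\in\cX$ for every $J$. Moreover, $f\in\cA$ and $A,\bar c\in\Ap$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The differentiated equation.} Give weight one to $\partial_t,\partial_{x_1},\partial_{x_2}$ and weight two to the other fields. Let $|J|$ be the total weight of $V^J$. The fields of weight one commute with $\cT$, while
\[
[\partial_{v_i},\cT]=\partial_{x_i},\qquad[w\partial_w,\cT]=-[d\partial_d,\cT]=w\partial_d=\cT-\partial_t-v'\cdot\nabla_{x'}.
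\]
By induction and \eqref{eq:conv}, we find
\begin{equation}\label{eq:diff}
LV^Jf=\bar c\,V^Jf+\sum b\,\partial_v^{\mathbf k}V^{J_2}f,\qquad|\mathbf k|\le2,\quad|J_2|<|J|.
\end{equation}
The sum is finite. Each $b$ is a polynomial in $v$ with coefficients smooth in $x$, possibly multiplied by some $K*V^{J_1}f$ with $J_1=J$ or $|J_1|<|J|$. The differentiation of the convolutions is justified once these $V^{J_1}f$ are known to lie in $\cH$.

\textbf{Step 2. Difference quotients.} Assume that all derivatives of $f$ of weight less than $n$ belong to $\cX$. Let $u=V^Jf$, and let $V\in\cV$ be such that $Vu$ has weight $n$. The flow $\varphi_h$ of $V$ translates or dilates one coordinate. It commutes with $\cR$ and changes $d$, $\delta$, $\jb v$ by bounded factors. For small $h<0$ put $\Delta_hu=u\circ\varphi_h-u$. Since $u\in\cH$,
\begin{equation}\label{eq:tau}
\Delta_hu\lesssim|h|^\tau
\end{equation}
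for some $\tau\in(0,1]$. We claim that \eqref{eq:tau} implies that $u_h=\Delta_hu/|h|^\tau$ is bounded in $\cH$, with an exponent $\beta>0$ independent of $\tau$.

First, $\Delta_h(K*V^{J_1}f)=O(|h|^\tau)$ for all $J_1$ in \eqref{eq:diff}, and likewise for $A$ and $\bar c$. If $|J_1|<|J|$, this follows from \eqref{eq:conv} and the induction hypothesis. If $J_1=J$, it follows from \eqref{eq:tau}, because $(K*u)\circ\varphi_h=K_h*(u\circ\varphi_h)$ with a kernel $K_h$ depending smoothly on $h$. Moreover, $VV^{J_2}f\in\cX$. Hence, for some $\eta>0$ determined by the induction hypothesis,
\[
\Delta_h(Lu)\lesssim|h|^\tau d^\eta\delta^{-2}.
\]

Next, $L(u\circ\varphi_h)-(Lu)\circ\varphi_h$ is bounded by $O(|h|^\tau)(|\nabla_vu|+|D_v^2u|)\circ\varphi_h$. If $V$ has weight two, there is the additional term $C|h|(|\nabla_{x'}u|+|w\partial_du|)\circ\varphi_h$. In that case $\partial_tu$ and $\nabla_{x'}u$ have weight $n-1$, so \eqref{eq:diff} gives $w\partial_du\lesssim d^\eta\delta^{-2}$. Altogether, $Lu_h\lesssim d^\eta\delta^{-2}$.

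Finally, $u-\alpha\cR u=V^J(\cM j[f]+g)$ on $\Gm$, where $d\partial_d$ acts as zero. The fields of weight two annihilate $j[f]$, and those of weight one commute with $j$. When we apply $|h|^{-\tau}\Delta_h$ and use the Leibniz rule, all terms are bounded in $C^\eta$ by the induction hypothesis, except possibly $\cM j[u_h]$. The claim now follows from Corollary \ref{cor:linear}(a).

The claim gives $\Delta_h^2u\lesssim|h|^{\tau+\beta}$. Summing the identity $\Delta_{2h}=2\Delta_h+\Delta_h^2$ over dyadic scales, we obtain \eqref{eq:tau} with $\min\{\tau+\beta/2,1\}$ in place of $\tau$. After finitely many steps $\tau=1$, and letting $h\to0$ in the claim yields $Vu\in\cH$. Then \eqref{eq:diff} for $Vu$ shows that $\delta^2LVu\in\cH_0$, and $Vu\in\cX$ by Corollary \ref{cor:linear}(b).

\textbf{Step 3. The field $Z$.} Where $|s|\ge1$, we use that $Z^k=s^{-k}w^k\partial_w^k$ and that $w^k\partial_w^k$ is a polynomial in $w\partial_w$. Where $|s|\le1$, the number $\delta$ is comparable to $d^{1/3}$, so $ZV^Jf\lesssim1$ by Step 2. We write the equation as
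\begin{equation}\label{eq:split}
w\partial_df-A_{33}\partial_w^2f=F:=2\sum_{i<3}A_{i3}\partial_w\partial_{v_i}f+B_3\partial_wf+F_{\rm tan},
\end{equation}
where
\[
F_{\rm tan}=\sum_{i,l<3}A_{il}\partial_{v_iv_l}f+\sum_{i<3}(B_i\partial_{v_i}f-v_i\partial_{x_i}f)-\partial_tf+\bar cf.
\]
Then $Z^2f=A_{33}^{-1}(s\,d\partial_df-d^{2/3}F)$, and the right-hand side contains $Z$ at most once. Suppose that $Z^lV^Jf\lesssim1$ for all $J$ and $l\le k$, where $k\ge1$. By \eqref{eq:conv}, the same derivatives of $A$ and $\bar c$ are $O(1)$. Applying $Z^{k-1}V^J$ to the last identity gives $Z^{k+1}V^Jf\lesssim1$ for $|s|\le1$, which completes the induction.
\end{proof}

In these spaces, pointwise bounds can be differentiated with an arbitrarily small loss. Let $\theta=d^{1/3}/r\in(0,1]$.

\begin{lemma}\label{lem:interp}
Let $\omega=r^a\theta^b$ with $a,b\ge0$. If $u\in\cA$ and $u=O(\omega)$, then $u\in\omega^{1-\eps}\cA$ for all $\eps\in(0,1)$. The same holds for $\Ap$.
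\end{lemma}

\begin{proof}
The flows of the fields in $\cV\cup\{Z\}$ change $\omega$ and $\jb v$ by bounded factors. Along short backward orbits, apply the one-dimensional inequality
\begin{equation}\label{eq:LK}
\|\psi\|_{C^l}\le C\|\psi\|_{L^\infty}^{1-l/k}\|\psi\|_{C^k}^{l/k}
\end{equation}
with $l=1$ and $k$ large, and iterate.
\end{proof}

\section{Expansions for stationary solutions in 1D}\label{sec:1D}

Let $L_0=w\partial_d-\partial_w^2$ and $H_\rho=(0,\rho^3)\times(-\rho,\rho)$. The homogeneous solutions of $L_0u=0$ are well known \cite{GJW99,KW26a,KW26c}. We need them for complex degrees, so we include a short derivation.

\begin{lemma}\label{lem:phi}
For $\zeta\in\mathbb C$ there is a solution $\phi_\zeta$ of $L_0\phi_\zeta=0$ in $\{d>0\}$, homogeneous of degree $\zeta$ and continuous on $\{d\ge0\}\setminus\{0\}$, such that
\begin{equation}\label{eq:trace}
\phi_\zeta(0,-w)=w^\zeta,\qquad\phi_\zeta(0,w)=2\cos\Big(\frac{\pi(\zeta+1)}3\Big)w^\zeta\qquad\text{for }w>0.
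\end{equation}
It is holomorphic in $\zeta$. Every solution that is homogeneous of degree $\zeta$ and bounded on $\{r=1,\ w<0\}$ is a multiple of $\phi_\zeta$. Moreover,
\begin{equation}\label{eq:clambda}
\partial_d\phi_\zeta=\zeta(1-\zeta)\phi_{\zeta-3},\qquad c_\lambda:=\frac1\sigma\int_\R\partial_d\phi_\lambda(1,w)\dd w>0.
\end{equation}
\end{lemma}

\begin{proof}
The function $d^{\zeta/3}Y(s)$ is a solution if and only if $Y''+\frac{s^2}3Y'-\frac\zeta3sY=0$. All solutions of this ODE are entire. We define $\phi_\zeta$ through the one that equals
\[
Y_\zeta(s)=9^{\zeta/3}\,U\big(-\tfrac\zeta3,\tfrac23,-\tfrac{s^3}9\big)\qquad\text{for }s<0,
\]
where $U$ is Tricomi's function. By \cite[\S13.7]{DLMF}, $Y_\zeta(-\tau)\sim\tau^\zeta$ as $|\tau|\to\infty$ with $|\arg\tau|\le\pi/3$, locally uniformly in $\zeta$. The power series of $Y_\zeta$ contains no exponent congruent to $2$ modulo $3$. Therefore
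\[
Y_\zeta(s)=e^{i\pi/3}Y_\zeta(-e^{i\pi/3}s)+e^{-i\pi/3}Y_\zeta(-e^{-i\pi/3}s),
\]
and \eqref{eq:trace} follows. The Wronskian of the ODE is a multiple of $e^{-s^3/9}$. Any solution independent of $Y_\zeta$ thus grows exponentially as $s\to-\infty$, which proves uniqueness.

For $\zeta<0$, uniqueness gives a representation by the Airy function:
\[
N_\zeta\,\phi_\zeta(d,w)=\int_0^\infty e^{-k^3d}\operatorname{Ai}(-kw)k^{-\zeta-1}\dd k,\qquad N_\zeta=\int_0^\infty\operatorname{Ai}(k)k^{-\zeta-1}\dd k>0.
\]
Since $k\operatorname{Ai}=\operatorname{Ai}''$, we have $N_{\zeta-3}=\zeta(\zeta-1)N_\zeta$. This proves the first identity in \eqref{eq:clambda} for $\zeta<0$, and then for all $\zeta$ by analyticity. The improper integral of $\operatorname{Ai}$ over $\R$ equals $1$. By dominated convergence, $N_\zeta\int\phi_\zeta(1,w)\dd w=\int_0^\infty e^{-k^3}k^{-\zeta-2}\dd k>0$ for $\zeta<-1$. We take $\zeta=\lambda-3$.
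\end{proof}

The roots of $2\cos(\pi(\zeta+1)/3)=\alpha$ are real and simple. The positive ones form the set
\[
\Sigma=\{\lambda+6k,\ 4-\lambda+6k:\ k=0,1,2,\dots\}\subset E.
\]

\begin{proposition}\label{prop:1D}
Let $b\in(0,\infty)\setminus\Sigma$. Let $u$ be regular in $\overline{H_1}$, with $|u|\le1$ and $|L_0u|\le r^{b-2}$. Assume that $g_1=(u-\alpha\cR u)|_{d=0}$ satisfies $|g_1|+|wg_1'|\le w^b$ for $0<w<1$. Then there are numbers $|\kappa_\zeta|\le C$ such that
\[
\Big|u-\sum_{\zeta\in\Sigma,\ \zeta<b}\kappa_\zeta\phi_\zeta\Big|\le Cr^b\quad\text{in }H_1,\qquad C=C(b,\alpha).
\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop:holder} with $\eta=\min\{b,1\}/3$, such functions are uniformly H\"older continuous in $\overline{H_{1/2}}$.

\textbf{Step 1. Exact solutions.} Let $\cB\subset C(\overline{H_1};\mathbb C)$ be the closed subspace of distributional solutions of $L_0u=0$ with $g_1=0$. They are regular by H\"ormander's theorem. The operators $\sD_\rho u(d,w)=u(\rho^3d,\rho w)$, $0<\rho\le1$, form a strongly continuous semigroup on $\cB$, and $\sD_{1/2}$ is compact.

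Fix $b'>b$ with $[b,b']\cap\Sigma=\emptyset$. Split $\cB=\cB_1\oplus\cB_2$ according to the spectrum of $\sD_{1/2}$, where $\cB_1$ corresponds to the part of modulus at least $2^{-b'}$. Elements of $\cB_2$ satisfy $|u|\le Cr^{b'}\|u\|_{L^\infty}$. The space $\cB_1$ is finite dimensional and invariant under all $\sD_\rho$, so $\sD_\rho=\rho^{\mathsf G}$ on $\cB_1$ for a matrix $\mathsf G$.

Every $u\in\cB$ vanishes at the origin, because $\alpha<1$. Hence the eigenvalues $\zeta$ of $\mathsf G$ satisfy $0<\operatorname{Re}\zeta\le b'$. An eigenvector is homogeneous of degree $\zeta$, so it is a multiple of $\phi_\zeta$. By \eqref{eq:trace}, $\zeta\in\Sigma$.

Suppose that $(\mathsf G-\zeta)u=\phi_\zeta$. Then $u-\partial_\zeta\phi_\zeta$ is a homogeneous solution of degree $\zeta$, hence a multiple of $\phi_\zeta$. So $\partial_\zeta\phi_\zeta$ satisfies the boundary condition, which is impossible at a simple root. We conclude that $\cB_1$ is spanned by the $\phi_\zeta$ with $\zeta\in\Sigma$, $\zeta<b$.

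\textbf{Step 2. Iteration.} By Step 1 there is $\rho\in(0,\frac12)$ such that every exact solution in $H_{1/2}$ bounded by $1$ is within $\rho^b/2$, on $H_\rho$, of an element of $\cB_1$ of bounded norm. By compactness, there is $\eps>0$ with the following property: if $|u|\le1$ and the bounds on $L_0u$ and $g_1$ hold with an extra factor $\eps$, then $|u-\Pi|\le\rho^b$ in $H_\rho$ for some $\Pi\in\cB_1$ of bounded norm. The function $\rho^{-b}\sD_\rho(u-\Pi)$ satisfies the same assumptions.

Starting from $\eps u$, we obtain bounded $\Pi_0,\Pi_1,\ldots\in\cB_1$ with
\[
\Big|\eps u-\sum_{l<k}\rho^{lb}\sD_\rho^{-l}\Pi_l\Big|\le\rho^{kb}\quad\text{in }H_{\rho^k}.
\]
All degrees in $\cB_1$ are smaller than $b$. Hence the series converges, and its tail is at most $C\rho^{kb}$ in $H_{\rho^k}$.
\end{proof}

\section{Optimal boundary regularity}\label{sec:opt}

By Proposition \ref{prop:conormal}, the flux $j[f]$ and the coefficient $a_0(y)=A_{33}(y,0,0)$ are smooth. So the boundary datum $G$ in \eqref{eq:flat} is smooth and rapidly decaying with all derivatives. Let $L_y=w\partial_d-a_0(y)\partial_w^2$. By \eqref{eq:split},
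\begin{equation}\label{eq:model}
r^2L_yf=(A_{33}-a_0)\,r^2\partial_w^2f+r^2F.
\end{equation}
Fix an even cutoff $\chi(w)\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and put $\Phi_\zeta=\chi(w)\phi_\zeta(a_0(y)d,w)$.

\begin{lemma}\label{lem:slice}
Let $b\in(0,\infty)\setminus\Sigma$, and let $u\lesssim1$ be regular with $r^2L_yu\lesssim r^b$. Assume that $g_1=u-\alpha\cR u$ satisfies $|g_1|+|w\partial_wg_1|\lesssim w^b$ on $\Gamma_-$. Then $u-\sum_{\zeta\in\Sigma,\,\zeta<b}\kappa_\zeta(y)\Phi_\zeta\lesssim r^b$ for some rapidly decaying functions $\kappa_\zeta$.
\end{lemma}

\begin{proof}
For fixed $y$, apply Proposition \ref{prop:1D} to $u(y,\rho^3d/a_0(y),\rho w)$ with $\rho=\jb{v'}^{-N}/C$. The powers of $\jb{v'}$ lost in this way are absorbed by the decay. Outside the corresponding box, $r$ is bounded below by a negative power of $\jb{v'}$, and the estimate is trivial.
\end{proof}

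\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1. The leading term.} Set
\[
f_0=\frac{G(y,0)}{1-\alpha},\qquad f_1=\frac{\partial_wG(y,0)}{1+\alpha},\qquad u=f-\chi(w)(f_0+f_1w)\in\cA.
\]
On $\Gm$, the function $u-\alpha\cR u$ is smooth and vanishes to second order at $w=0$. Since $f\in\cH$, there is $\eps\in(0,\lambda)$ with $u\in r^\eps\cA$ and $A_{33}-a_0=O(r^\eps)$.

If $u\in r^b\cA$ with $0<b\le\lambda$, then \eqref{eq:model} gives $r^2L_yu\lesssim r^{b+\eps}$. We apply Lemma \ref{lem:slice} with an exponent $b'\in(b+\eps/2,b+\eps)\setminus\{\lambda\}$. If $b'<\lambda$, Lemma \ref{lem:interp} gives $u\in r^{b+\eps/2}\cA$, and we repeat the argument. After finitely many steps, we find $\kappa(y)$ and $b'>\lambda$ with
\[
e:=u-\kappa\Phi_\lambda\lesssim r^{b'}.
\]

By \eqref{eq:trace}, the functions $\kappa_l(y)=2^{l\lambda}u(y,0,-2^{-l})$ converge to $\kappa$ at a geometric rate. Their $C^k$ norms are at most $C_k2^{l\lambda}$, with rapid decay in $v'$. Interpolating for $\kappa_{l+1}-\kappa_l$, we see that $\kappa$ is smooth and rapidly decaying with all derivatives. By \eqref{eq:clambda} and homogeneity, $\kappa\Phi_\lambda\in r^\lambda\cA$. So $e\in\cA$, and Lemma \ref{lem:interp} gives $e\in r^\lambda\cA$. Thus $u\in r^\lambda\cA$, and
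\begin{equation}\label{eq:grad}
\partial_yf\lesssim1,\qquad\partial_wf\lesssim r^{\lambda-1},\qquad\partial_w^2f\lesssim r^{\lambda-2},\qquad\partial_df\lesssim r^{\lambda-3}.
\end{equation}
For the last bound we use $d\partial_du\lesssim r^\lambda$ if $|s|\le1$, and \eqref{eq:split} if $|s|\ge1$.

\textbf{Step 2. Proof of (i).} The kernel $K_a$ has degree $\gamma+2\ge-1$, so it is locally integrable in $v'$, uniformly in $w$. Since $\int r^{\lambda-3}\dd w=Cd^{\sigma-1}$, we get $\partial_dA=O(d^{\sigma-1})$. Hence $A_{33}-a_0=O(d^\sigma+|w|)=O(r)$, and \eqref{eq:model} gives $r^2L_yu\lesssim r^{1+\lambda}$. By Lemmas \ref{lem:slice} and \ref{lem:interp},
\begin{equation}\label{eq:e}
e\lesssim r^{1+\lambda},\qquad e\in r^{\lambda+3/4}\cA,\qquad\partial_de\lesssim r^{\lambda-9/4}.
\end{equation}
The last bound follows as in \eqref{eq:grad}, using $L_ye\lesssim r^{\lambda-1}$. The first bound is the expansion in (i), since $\bar z$ differs from the point with coordinates $(y,0,0)$ by $O(d)$.

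For the H\"older estimate, the decay allows us to consider only pairs $z,\tilde z$ in one chart. The flattening changes their kinetic distance $\rho$ by at most a polynomial factor. We have $|y-\tilde y|=O(\rho)$, $|w-\tilde w|\le\rho$ and $|d-\tilde d|\le\rho^3+\rho^2|\tilde w|$.

If $r(\tilde z)\le C\rho$, then also $r(z)\le C'\rho$, and $f(z)-f(\tilde z)\lesssim\rho^\lambda$ because $u\lesssim r^\lambda$. Otherwise, for $C$ large, $r$ is comparable to $r(\tilde z)$ on the segment joining the two points. Then \eqref{eq:grad} gives $f(z)-f(\tilde z)\lesssim\rho+\rho r^{\lambda-1}+\rho^2r^{\lambda-2}\le C\rho^\lambda$.

\textbf{Step 3. Proof of (ii).} We absorb the Jacobian into $\varphi$. By \eqref{eq:e},
\[
\big|\partial_d(\varphi f)-\varphi(x',0,v',0)\,\kappa(y)\,\partial_d[\phi_\lambda(a_0d,w)]\big|\le C_q\jb{v'}^{-q}r^{\lambda-9/4}.
\]
By homogeneity, $\int\partial_d[\phi_\lambda(a_0d,w)]\dd w=\sigma c_\lambda a_0^\sigma d^{\sigma-1}$ and $\int r^{\lambda-9/4}\dd w=Cd^{\sigma-3/4}$. Therefore
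\begin{equation}\label{eq:dm}
\partial_dm_\varphi=\sigma d^{\sigma-1}\int\varphi\dd\nu+O(d^{\sigma-3/4}).
\end{equation}
The derivatives of $m_\varphi$ in $(t,x')$ are bounded, so (ii) follows by integration.

\textbf{Step 4. Proof of (iii).} Consider a compact set on which $|w|\ge2w_1>0$. All derivatives of $f$, $A$, $\bar c$ in $(y,w)$ are bounded there, and by \eqref{eq:split} so are those of $\partial_df$.

Let $\chi_1(w)$ be supported in $(-w_1,w_1)$ and equal to $1$ near $0$, and let $K\in\{K_a,K_c\}$. By \eqref{eq:grad}, $\partial_d(K*((1-\chi_1)f))$ is bounded. The function $K*(\chi_1f)$ is a velocity average with a smooth test function, so \eqref{eq:dm} applies to it. Hence $\partial_d(K*f)=\sigma d^{\sigma-1}K*\nu+O(d^{\sigma-3/4})$. Differentiating \eqref{eq:flat} in $d$ gives
\[
w\,\partial_d^2f=\sigma d^{\sigma-1}Q(\nu,f|_{d=0})+O(d^{\sigma-3/4}).
\]
All other second derivatives are bounded, so $f\in C^{1,\sigma}$. The expansion follows by integrating twice. Returning to the original velocity variable affects only the linear term and the remainder.
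\end{proof}

\section{Expansions of arbitrary order}\label{sec:all}

We use the two dilation fields
\[
R=3d\partial_d+w\partial_w,\qquad S=3d\partial_d.
\]
We write $u=O_-(\omega)$ if $u=O(\omega^{1-\eps})$ for all $\eps\in(0,1)$. For $u\in\Ap$ and $\omega=r^a\theta^b$, Lemma \ref{lem:interp} shows that this bound passes to all $Z^kV^Ju$, with rapid decay if $u\in\cA$. We use this fact freely.

A nonzero polynomial is \emph{admissible} if all its roots lie in $E$. For $a>0$, let $\cP^a$ be the space of $u\in\Ap$ for which there is an admissible $P$ with
\begin{equation}\label{eq:P}
P(R)u=O_-(r^a),\qquad P(S)u=O_-(\theta^a),\qquad P(R)P(S)u=O_-(r^a\theta^a)=O_-(d^{a/3}).
\end{equation}
We may replace $P$ by any admissible multiple. The space $\cP^a$ is invariant under $\cV$. By Taylor's formula, it contains all functions that are smooth up to the wall and have polynomially growing derivatives.

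If $P_1,P_2$ are admissible, there is an admissible $P$ such that
\begin{equation}\label{eq:ideal}
P(X+Y)\text{ lies in the ideal of }\mathbb C[X,Y]\text{ generated by }P_1(X)\text{ and }P_2(Y).
\end{equation}
Indeed, take the characteristic polynomial of multiplication by $X+Y$ on the quotient ring. By the Leibniz rule, $P(R)(u_1u_2)$ is then a combination of terms $R^iP_1(R)u_1\cdot R^lu_2$ and $R^iu_1\cdot R^lP_2(R)u_2$. The same holds for $S$. Hence $\cP^a$ is an algebra.

\begin{lemma}\label{lem:push}
Let $u\in\cP^a\cap\cA$.
\begin{itemize}
\item[(a)] There are an admissible $P_1$ and an integer $n_0$ such that $P_1(S)\int\psi u\dd w=O_-(d^{a/3})$ for every $\psi(w)\in C^{n_0}$ with polynomially growing derivatives. The bound decays rapidly in $v'$ and is linear in a weighted $C^{n_0}$ norm of $\psi$.
\item[(b)] We have $K_a*u\in\cP^a$ and $K_c*u\in\cP^a$.
\end{itemize}
\end{lemma}

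\begin{proof}
Let $P$ be as in \eqref{eq:P}, and write $\sW\psi=\partial_w(w\psi)$.

(a) Integration by parts gives $S\int\psi u\dd w=\int\psi\,Ru\dd w+\int(\sW\psi)u\dd w$. For an integer $k\ge a$ we have $\prod_{l=1}^k(\sW-l)=w^k\partial_w^k$. By \eqref{eq:ideal}, an admissible polynomial in $S$ maps $\int\psi u\dd w$ to a combination of terms
\[
\int(\sW^l\psi)\,R^iP(R)u\dd w\qquad\text{and}\qquad\int w^k(\partial_w^k\sW^l\psi)\,R^iu\dd w.
\]
Now apply $P(S)$ under the integrals. For the first terms we use the third bound in \eqref{eq:P}. For the others we use the second bound and $|w|\theta\le d^{1/3}$. Note that $P_1$ and $n_0$ depend only on $P$ and $a$.

(b) The case of a Dirac mass is trivial. By Taylor expansion in $d$, it suffices to treat a kernel $K$ that is independent of $d$ and has degree $m\in\{\gamma,\gamma+2\}$, $m>-3$.

\textbf{Step 1. The second bound in \eqref{eq:P}.} We evaluate at a point $(y,d,w_0)$ with $|w_0|\ge d^{1/3}$, since otherwise $\theta$ is comparable to $1$. Let $\rho=\min\{|w_0|,1\}$, so that $d^{1/3}/\rho=O(\theta)$. Let $\chi_1$ be supported in $(-\frac12,\frac12)$ and equal to $1$ near $0$. The function $(1-\chi_1(w/\rho))P(S)u$ is $O_-((d^{1/3}/\rho)^a)$ with rapid decay, so its convolution with $K$ satisfies the required bound.

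The remaining part of $K*u$ equals
\[
\iint\psi(w)\,u_\rho(t,x',v_*',d/\rho^3,w)\dd w\dd v_*',\qquad\psi(w)=\rho K(v'-v_*',w_0-\rho w)\chi_1(w),
\]
where $u_\rho(y,d,w)=u(y,\rho^3d,\rho w)$. The functions $u_\rho$ and their $R$-derivatives satisfy \eqref{eq:P} for $d\le1$, $|w|\le1$, uniformly in $\rho$. Moreover, $\|\psi\|_{C^{n_0}}\le C\rho(|v'-v_*'|+|w_0|)^m$. Since $m>-3$, the integral of this quantity against a rapidly decaying function of $v_*'$ is $O(1)$. By the proof of (a), $P_1(S)$ maps the remaining part to $O_-((d/\rho^3)^{a/3})$.

\textbf{Step 2. The third bound.} We have $R(K*u)=K*Ru+(\sW K)*u$. Euler's identity reads $(\sW-m-3)K=-\sum_{i<3}\partial_{v_i}(v_iK)$. By iteration, $\prod_{l=0}^{n-1}(\sW-m-3-l)K$ is a sum of $v'$-derivatives of kernels of degree $m+n$. The roots $m+3+l$ belong to $E$, and we choose $n$ with $m+n>n_0+a+1$.

By \eqref{eq:ideal}, there is an admissible $P_2$ such that $P_2(R)(K*u)$ is a finite sum of functions $H=K'*u'$ of two types:
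\begin{itemize}
\item $K'$ has degree $m$ and $u'=R^iP(R)u$;
\item $K'$ has degree $m+n$ and $u'=R^i\partial_{v'}^{\mathbf k}u$.
\end{itemize}
With $P_3=PP_1$, both types satisfy
\begin{equation}\label{eq:H3}
P_3(S)H=O_-(d^{a/3}).
\end{equation}
This follows from \eqref{eq:P} for the first type and from (a) for the second. It proves the third bound.

\textbf{Step 3. The first bound.} Let $b\in(\lceil a\rceil-1,a)$. Both types are $C^b$ in $w$, uniformly in $d$. For the first type this follows from $\partial_w^lu'\lesssim r^{b-l}$, and for the second from the regularity of $K'$. Hence
\[
H=\sum_{0\le l<a}w^lH_l(y,d)+O(|w|^b),\qquad H_l=\frac1{l!}\partial_w^lH|_{w=0}.
\]
The field $R$ commutes with taking this Taylor polynomial, and $R^iH$ is a sum of functions of the same type as $H$. So all $R$-derivatives of the remainder are $O(|w|^b)$.

By \eqref{eq:H3} and $\partial_w=d^{-1/3}Z$,
\[
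P_3(R-l)(w^lH_l)=w^lP_3(S)H_l=O(|w|^ld^{(b-l)/3})=O(r^b).
\]
Thus $\prod_{0\le l<a}P_3(R-l)H=O_-(r^a)$, which proves the first bound.
\end{proof}

\begin{proposition}\label{prop:all}
We have $f\in\cP^a$ for every $a>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:grad}, $Rf=O(r^\lambda)$ and $Sf=O(r^\lambda\theta^3)$. So $f\in\cP^\lambda$ with $P(X)=X$. Assume $f\in\cP^a$ with $a\ge\lambda$. Then $A,\bar c\in\cP^a$ by Lemma \ref{lem:push}.

\textbf{Step 1. Improvement at $\Gamma_\pm$.} By \eqref{eq:split},
\[
Sf=3dw^{-3}F_1,\qquad F_1=w^2(A_{33}\partial_w^2f+F)\in\cP^a.
\]
Let $P$ satisfy \eqref{eq:P} for both $f$ and $F_1$, and let $P_1(X)=XP(X-3)$. Then $P_1(S)f=3dw^{-3}P(S)F_1$, and $dw^{-3}$ commutes with $R$. For $|s|\ge1$ we obtain
\begin{equation}\label{eq:side}
P_1(S)f=O_-(\theta^{a+3}),\qquad P(R)P_1(S)f=O_-(r^a\theta^{a+3}).
\end{equation}
For $|s|\le1$, these bounds hold because $\theta$ is comparable to $1$.

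\textbf{Step 2. Improvement at $\Gamma_0$.} The operators $r\partial_w$, $r^2\partial_w^2$ and $r^2L_y$ commute with $R$, and $R\circ r=r(R+1)$. In \eqref{eq:model}, both factors $A_{33}-a_0$ and $r^2\partial_w^2f$ are $O(r^\lambda)$, and each is mapped to $O_-(r^a)$ by an admissible polynomial in $R$. By \eqref{eq:ideal}, their product is mapped to $O_-(r^{a+\lambda})$ by such a polynomial. Similarly, $rF$ is mapped to $O_-(r^a)$, and so $r^2F$ is mapped to $O_-(r^{a+1})$. Thus there is an admissible $P_2$ such that $u=P_2(R)f$ satisfies
\[
r^2L_yu=O_-(r^{a+\lambda}),\qquad u-\alpha\cR u=P_2(w\partial_w)G\quad\text{on }\Gm.
\]
We include in $P_2$ the factors $X-l$ for all integers $0\le l\le a+1$. Then the boundary datum vanishes to order at least $a+1$ at $w=0$.

For $b<a+\lambda$ close to $a+\lambda$, Lemma \ref{lem:slice} gives
\[
u=\sum_{\zeta\in\Sigma,\ \zeta<a+\lambda}\kappa_\zeta(y)\Phi_\zeta+O(r^b).
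\]
For $|w|\le1$, the sum has bounded $R$-derivatives and is annihilated by $\prod_\zeta(R-\zeta)$. We apply \eqref{eq:LK} to the remainder along the orbits of $R$, and find
\begin{equation}\label{eq:front}
\prod_{\zeta\in\Sigma,\ \zeta<a+\lambda}(R-\zeta)\,P_2(R)f=O_-(r^{a+\lambda}).
\end{equation}

\textbf{Step 3. Conclusion.} Let $\tilde P$ be the product of the polynomials in \eqref{eq:side} and \eqref{eq:front}. Then $\tilde P(R)\tilde P(S)f$ is both $O_-(r^{a+\lambda})$ and $O_-(r^a\theta^{a+3})$. The geometric mean of these bounds with weights $\frac1{a+3}$ and $\frac{a+2}{a+3}$ is $O_-(r^{a'}\theta^{a+2})$, where $a'=a+\lambda/(a+3)$. Hence $f\in\cP^{a'}$. The iterates of $a\mapsto a'$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
The first assertion is contained in Proposition \ref{prop:conormal}. Take $a>N$. By Proposition \ref{prop:all}, $P(R)f\in r^N\cA$ for an admissible $P$.

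For fixed $y$ and $s$, this is an ODE with constant coefficients in the variable $\log r$. We solve it by variation of constants. For roots smaller than $N$ we integrate from $r=0$, and for roots larger than $N$ from a fixed small value of $r$. This gives the terms $r^\zeta(\log r)^k$ with $\zeta<N$ a root of $P$, plus a remainder $O(r^N)$. The fields in $\cV\cup\{Z\}$ commute with $R$, so the formulas can be differentiated. Hence the coefficients and $r^{-N}$ times the remainder have locally bounded derivatives of all orders along these fields. This is the expansion near $\Gamma_0$.

The other two expansions follow in the same way from ODEs in $\log d$. Near $\Gamma_\pm$ we use the second bound in \eqref{eq:P}. For $m_\varphi$ we apply Lemma \ref{lem:push}(a) to $\varphi f$ with $\psi=1$, and integrate in $v'$.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

We first construct a subsolution with a cusp at the grazing set.

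\begin{lemma}\label{lem:sub}
Consider a region in which $a_-\le A_{33}\le\Lambda a_-$ and $|B|\le\Lambda$, where $a_->0$. There are a regular function $\psi(d,w)$ and constants $c,C>0$, depending only on $a_-$ and $\Lambda$, such that
\[
L\psi\le-cd^{-1/3}+C,\qquad\big|\psi+|w|/2\big|\le Cd^{1/3},\qquad\psi(d,0)\ge cd^{1/3}.
\]
\end{lemma}

\begin{proof}
After rescaling $d$, we may assume $a_-=1$. Let $\ell=6\Lambda+6$, and define $Y$ by
\[
Y(0)=1,\qquad Y'(0)=-\tfrac52,\qquad Y''=\mathbf 1_{[-1,2]}-\mathbf 1_{[-\ell-4,-\ell]}.
\]
Then $Y'=\mp\frac12$ near $\pm\infty$. For $\psi=d^{1/3}Y(s)$ and $\tilde Y=sY'-Y$,
\[
w\partial_d\psi-a\partial_w^2\psi=-d^{-1/3}\big(aY''+s\tilde Y/3\big).
\]
Since $\tilde Y'=sY''$, we have $\tilde Y=s^2/2-1$ on $[-1,2]$, $\tilde Y=1$ for $s\ge2$, and $\tilde Y\le-\frac12$ for $s\le-1$. Hence $aY''+s\tilde Y/3\ge\frac16$ for all $a\in[1,\Lambda]$. After mollifying $Y$ at a small scale with an even kernel, this holds with $\frac17$. The drift term is bounded because $\partial_w\psi=Y'(s)$.
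\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(a) Fix $(t,\bar x)$ with $\kappa(t,\bar x,\cdot)\not\equiv0$. The first two claims follow from the expansions in Theorem \ref{thm:main} and \eqref{eq:trace}.

For the third, use orthonormal coordinates $v=(v',w)$ and identify $\nu$ with its density, a Schwartz function on $\R^2$. By \eqref{eq:e}, on the wall and as $w\nearrow0$,
\[
\partial_w^2f=\lambda(\lambda-1)\kappa|w|^{\lambda-2}+O(|w|^{\lambda-5/4}).
\]
The other second derivatives in $v$ are $O(|w|^{\lambda-1})$, and $c*\nu=O(|w|^{-1})$. Since $\gamma+2\ge-1$, the matrix $a*\nu$ is continuous. Its normal entry on $\{w=0\}$ is $\Pi=|\cdot|^{\gamma+2}*\nu$, with the convolution taken in $\R^2$. Therefore
\[
\lim_{w\nearrow0}|w|^{2-\lambda}Q(\nu,f)(v',w)=\lambda(\lambda-1)\kappa(v')\Pi(v').
\]
By Theorem \ref{thm:main}(iii), it suffices to show that $\kappa\Pi\not\equiv0$. This is clear if $\kappa\ge0$.

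Suppose that $\kappa\Pi\equiv0$ and $\gamma\notin\{-2,0\}$. Then the smooth function $\Pi$ vanishes on the open set $\{\nu\ne0\}$, and so does $\Delta^2\Pi$. As $\gamma+2$ is not an even integer, the Fourier transform of $\Delta^2|v'|^{\gamma+2}$ in $\R^2$ is $c_\gamma|\xi|^{-\gamma}$ with $c_\gamma\ne0$. Hence $0=\int\nu\,\Delta^2\Pi$ is a nonzero multiple of $\int|\xi|^{-\gamma}|\hat\nu|^2$, which contradicts $\nu\ne0$.

(b) We have $Lf\ge0$, and the coefficients are smooth in the interior. Suppose that $f$ vanishes at an interior point $(t,x,v)$ with $0<t<T$. By Bony's maximum principle \cite{Bon69}, the zero propagates along all diffusion directions, so $f(t,x,\cdot)\equiv0$. This contradicts \eqref{eq:H}. Thus $f>0$ in the interior.

Let $z_0=(y_0,0,0)$ with $t_0<T$, and let $W=\psi-|z-z_0|^2$. For small $\rho$ we have $LW<0$ in $B_\rho(z_0)\cap\{d>0\}$. On the wall, $W<0$ except at $z_0$. So the part of $\partial B_\rho(z_0)\cap\{d\ge0\}$ where $W\ge0$ is a compact subset of the interior. By the maximum principle, $f\ge\eps W$ in the half ball for some $\eps>0$. In particular, $f(y_0,d,0)\ge cd^{1/3}$ for small $d$.

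Here $f_0=f_1=0$. By Theorem \ref{thm:main}(i), the lower bound forces $\kappa(y_0)\ne0$. Finally, $\kappa\ge0$ because $f\ge0$ on $\Gamma_+$.

(c) \textbf{Step 1. Choice of the datum.} Let $u=f/\mu$. Fix $x_0\in\partial\Omega$ and a unit vector $v_0$ tangent to $\partial\Omega$ at $x_0$. In flattened coordinates, set
\[
\varrho_\pm=|x-x_0|^2+|v\mp v_0|^2,\qquad D_\pm=\{\varrho_\pm\le\rho^2,\ d\ge0\}.
\]
We take $\rho$ small, so that these sets are disjoint and the original velocities lie in $B_2$.

Let $\tilde L=L-2A\nabla_v\log\mu\cdot\nabla_v$. By Lemma \ref{lem:ell} and Proposition \ref{prop:decay}, $|u|+|\tilde Lu|\le C_0$ on $(0,T]\times D_\pm$, and Lemma \ref{lem:sub} applies to $\tilde L$ there. The constants are the same for all solutions satisfying \eqref{eq:H} with $f(0)\le2\mu$.

The boundary condition says that $u-\alpha\cR u$ does not depend on $v$ on $\Gm$. Hence $u$ does not depend on $v$ on $\Gamma_0$, and
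\begin{equation}\label{eq:convex}
u(y,0,w)=\alpha u(y,0,-w)+(1-\alpha)u(y,0,0)\qquad\text{for }w>0.
\end{equation}

We use the barriers
\[
W_\pm=\eps\psi+t-\tau-C_2(\varrho_\pm+C_1t)^2,
\]
and choose the constants in the following order.
\begin{itemize}
\item Take $\rho$ so small that $\psi\le1$ and $\eps\tilde L\psi\le-C_0-2$ in $D_\pm$.
\item Take $C_1$ so large that $\tilde L(\varrho_\pm+C_1t)^2\ge0$. This is possible since $|\nabla_v\varrho_\pm|^2\le4\varrho_\pm$.
\item Take $C_2$ so large that $W_\pm\le-C_0-1$ where $\varrho_\pm=\rho^2$.
\item Take $t_1\in(0,T)$ and $\tau>0$ with $t_1-\tau-C_2C_1^2t_1^2>0$.
\end{itemize}
There is $d_1>0$ such that $\psi\le\tau$ for $d\le d_1$. Let $h_0\in C_c^\infty(\Omega\times B_2)$ be odd in $v$, with $|h_0|\le1$, $h_0\ge0$ on $D_+$, and $h_0=1$ on $D_+\cap\{d\ge d_1\}$.

\textbf{Step 2. Comparison.} Let $f(0)=(1+\eps h_0)\mu$ and suppose that $\kappa\equiv0$. We claim that
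\[
\Xi_\pm:=\pm(u-1)-W_\pm\ge0\quad\text{in }[0,T]\times D_\pm.
\]
This holds for $t=0$ and for $\varrho_\pm=\rho^2$. Suppose that $\Xi_\pm$ has a negative minimum. Since $\tilde L\Xi_\pm\ge1$, Lemma \ref{lem:out}(a) excludes interior points and $\Gamma_+$.

On the wall, $W_\pm$ is even in $w$ and strictly decreasing in $|w|$. Thus \eqref{eq:convex} gives
\[
\Xi_\pm(y,0,w)>\alpha\,\Xi_\pm(y,0,-w)+(1-\alpha)\,\Xi_\pm(y,0,0)\qquad\text{for }w>0,
\]
which excludes $\Gamma_-$. Finally, Theorem \ref{thm:main}(i) with $\kappa=0$ gives
\[
\Xi_\pm(y,d,0)-\Xi_\pm(y,0,0)\le-c\eps d^{1/3}+Cd^{(1+\lambda)/3}<0
\]
for small $d>0$. This excludes $\Gamma_0$ and proves the claim.

It follows that $u(t_1,x_0,v_0)>1>u(t_1,x_0,-v_0)$. This is impossible, because $u$ does not depend on $v$ on $\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
We use the following consequence of the main theorem of \cite{OW26} for diffuse reflection. There are $\eps_*,C>0$, depending only on $\Omega$ and $\gamma$, with this property. If $\eps\le\eps_*$, $h_0\in C_c^\infty(\Omega\times B_2)$, $|h_0|\le1$ and $\iint\mu h_0=0$, then the datum $(1+\eps h_0)\mu$ generates a global weak solution $f\ge0$. It is continuous on $[0,\infty)\times\overline\Omega\times\R^3$ and satisfies $|f-\mu|\le C\eps\sqrt\mu$.

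For small $\eps$, this solution satisfies \eqref{eq:H} with $M_0$ independent of $h_0$. It is smooth in the interior by the Schauder bootstrap of \cite{HS20,Sne20}, which is local in $(t,x)$ once a Gaussian bound is known. Hence it is a solution in our sense. We choose $h_0$ as in Theorem \ref{thm:sharp}(c), for which $\iint\mu h_0=0$ by oddness, and apply Theorem \ref{thm:sharp}(a).
\end{proof}

\end{document}
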